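\documentclass[11pt]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{cite}

\let\doendproof\endproof
\renewcommand\endproof{~\hfill\qed\doendproof}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\sym}{sym}
\newcommand{\NP}{\mathsf{NP}}

\title{Single-Exponential Crossing Minimization for $1$-page and $2$-page Drawings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle
\begin{abstract}
We show that the $2$-page crossing number $k$ of an $n$-vertex graph of treewidth $t$ can be computed in time $2^{O(k+t)}n^{O(1)}$, and also in time $2^{O(k+t\log t)}n$. Under the Exponential Time Hypothesis the first bound is optimal in each of its two parameters; the lower bound for $k$ is new, and holds already for treewidth six. As consequences, we compute the $1$-page crossing number in time $2^{O(k)}n$ and the ordinary crossing number in time $2^{O(k)}n^{O(1)}$. The best previous dependence on $k$ for both of these problems was $2^{O(k\log k)}$.
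\end{abstract}

\pagestyle{plain}

\section{Introduction}

A \emph{book drawing} of a graph $G$ consists of an ordering of its vertices along a line, the \emph{spine}, and an assignment of each edge to a half-plane bounded by this line, its \emph{page}. Two edges cross when they share a page and their four endpoints interleave. We write $\crs_1(G)$ and $\crs_2(G)$ for the least number of crossings achievable with one and with two pages, and $\crs(G)$ for the ordinary crossing number in the plane.

It is $\NP$-complete to decide whether $\crs_2(G)=0$~\cite{CLR}, so bounding the number of crossings does not by itself make the $2$-page problem tractable. Bannister and Eppstein~\cite{BE} proved that $k=\crs_2(G)$ can be computed in time $f(k,t)\,n$ for graphs of treewidth $t$, and that $k=\crs_1(G)$ can be computed in time $f(k)\,n$ for all graphs. Their functions $f$ come from applying Courcelle's theorem to formulas of length exponential in $k$, and are not given explicitly. They asked how far dynamic programming could reduce this dependence, and whether the $2$-page problem is $\NP$-hard for fixed treewidth. In this paper we determine the dependence for the $2$-page problem up to a constant factor in the exponent, assuming the Exponential Time Hypothesis (ETH)~\cite{IPZ}.

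\subsection{New results}
Our main result is an algorithm that computes $\crs_2(G)$ in time $2^{O(k+t)}n^{O(1)}$ (Theorem~\ref{thm:main}). A simpler version keeps the linear dependence on $n$ of~\cite{BE}, and takes time $2^{O(k+t\log t)}n$ (Theorem~\ref{thm:linear}). In the other direction, we show that for graphs of treewidth at most six the problem is $\NP$-hard and, under ETH, cannot be solved in time $2^{o(k)}n^{O(1)}$ (Theorem~\ref{thm:lower}). Time $2^{o(t)}n^{O(1)}$ is already known to be impossible under ETH for $k=0$, so neither term of the exponent $O(k+t)$ can be improved.

We then derive two algorithms that need no assumption on treewidth. We compute $\crs_1(G)$ in time $2^{O(k)}n$ (Theorem~\ref{thm:one}) and $\crs(G)$ in time $2^{O(k)}n^{O(1)}$ (Theorem~\ref{thm:plane}), where in each case $k$ is the number being computed. All of our algorithms are deterministic and produce a drawing.

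The proof of the main result has two parts. First, we show that some optimal drawing alternates only $O(k+t)$ times along the spine between the two sides of each separation in a given decomposition. This yields a dynamic program whose only superexponential ingredient is the order of the separator vertices. Second, we restrict this order to a list of $2^{O(k+t)}$ candidates. To do so we connect the separator by a tree with few automorphisms. An \emph{unlabeled} picture of this tree in the unknown drawing takes only $O(k+t)$ bits to describe, and leaves few choices for the labels.

\subsection{Related work}
For the case $k=0$, Ganian et al.~\cite{GMOPR} gave an algorithm for $2$-page embedding that is single-exponential in the treewidth. They also observed that ETH excludes time $2^{o(\sqrt n)}$, which implies the lower bound in $t$ mentioned above because planar graphs have treewidth $O(\sqrt n)$. Their algorithm uses sphere-cut decompositions~\cite{DPBF}, and so depends on the planarity of the input. For general $k$ we know of no improvement on~\cite{BE}. For one page, Kobayashi, Ohtsuka and Tamaki~\cite{KOT} obtained time $2^{O(k\log k)}n$.

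Grohe~\cite{Grohe} proved that the ordinary crossing number is fixed-parameter tractable, and conjectured that it can be computed in time $2^{O(k)}n$. Lokshtanov et al.~\cite{LPSSXZ} achieved $2^{O(k\log k)}n$, by treewidth reduction and dynamic programming. Theorem~\ref{thm:plane} gives the conjectured dependence on $k$, but not the conjectured dependence on $n$. Hlin\v{e}n\'y and Khazaliya~\cite{HK} showed that computing $\crs(G)$ is $\NP$-hard for bounded pathwidth. By subdividing edges, their result already implies $\NP$-hardness of the $2$-page problem for bounded treewidth, so the main content of Theorem~\ref{thm:lower} is its tight exponent. For layered drawings, Fomin et al.~\cite{FGISZ} gave subexponential algorithms for two and three layers, and excluded time $2^{o(k/\log k)}n^{O(1)}$ for five layers.

We use several known techniques. We reroute the spine by Arora's patching argument~\cite{Arora}; Ganian et al.\ similarly make the spine well behaved with respect to a fixed set of curves. Bounding the alternations between a solution and a decomposition is in the spirit of Boja\'nczyk and Pilipczuk~\cite{BP}. Our trees are found by a local search in the style of F\"urer and Raghavachari~\cite{FR}, which we analyze by the sampling argument from the proof of the crossing lemma~\cite{AZ}. Theorem~\ref{thm:plane} also uses iterative compression~\cite{RSV} and Baker's layering~\cite{Baker}.

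\section{Preliminaries}

\subsection{Drawings and spines}
Input graphs are simple, but auxiliary plane graphs may have loops and multiple edges. All curves are polygonal, lie on the sphere, and are in general position. In a \emph{drawing}, no edge crosses itself and no three edges cross at one point. The \emph{planarization} of a drawing is the plane graph obtained by turning each crossing into a degree-four vertex, which we call a \emph{crossing point}.

A \emph{spine} for a drawing of $G$ is a simple closed curve that passes through all vertices of $G$ and avoids the interiors of all edges. At each vertex the spine has two \emph{ends}, the two directions in which it leaves that vertex. Two edges on the same side of a spine must cross if their endpoints interleave. Therefore $\crs_2(G)\le k$ if and only if some drawing of $G$ with at most $k$ crossings has a spine.

\begin{lemma}[Patching~\cite{Arora}]\label{lem:patch}
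Consider a simple closed curve and finitely many arcs with disjoint interiors. By changing the curve only in arbitrarily thin neighborhoods of closed subarcs of these interiors, we can make it cross each arc at most twice, while still crossing every arc that it crossed before.
\end{lemma}
\begin{proof}
Cut the curve at three crossings that are consecutive along an arc, leaving loose ends $l_1,l_2,l_3$ on one side and $r_1,r_2,r_3$ on the other. Consecutive crossings have opposite directions. So, up to exchanging the two sides, the three pieces of the curve join $r_1$ to $r_2$, $l_2$ to $l_3$, and $r_3$ to $l_1$. Connecting $l_1$ to $l_2$, $r_2$ to $r_3$, and $l_3$ to $r_1$ gives a simple closed curve with two fewer crossings. Repeat this as long as possible.
\end{proof}

\begin{lemma}\label{lem:subdivide}
Let $F$ be a set of edges in a drawing, each involved in at most $j$ crossings. Suppose that a simple closed curve passes through all vertices, crosses every edge of $F$, and avoids all crossing points and the interiors of all other edges. Then the edges of $F$ can each be subdivided $2j+2$ times so that the resulting drawing has a spine.
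\end{lemma}
\begin{proof}
The crossing points cut each edge of $F$ into at most $j+1$ arcs. After applying Lemma~\ref{lem:patch} to these arcs, the curve crosses each edge of $F$ between $1$ and $2j+2$ times. Place a subdivision vertex at each of these points. Place any remaining subdivision vertices next to one of them, and bend the curve to touch these too.
\end{proof}

\subsection{Treewidth and branch decompositions}
The $2$-page crossing number of a graph is the sum of those of its blocks, because book drawings that share one vertex can be cyclically shifted and concatenated. In Sections 2--4 we therefore assume that $G=(V,E)$ is $2$-connected. We also assume that $k$ is given and test whether $\crs_2(G)\le k$; trying $k=0,1,2,\dots$ in turn does not change our time bounds.

A \emph{branch decomposition} of $G$ is a rooted ordered binary tree whose leaves are the edges of $G$. For a node $x$, let $E_x$ be the set of leaves below $x$ and $G_x$ the subgraph formed by them. The \emph{boundary} $S_x$ is the set of vertices incident to edges of both $E_x$ and $E\setminus E_x$. The other vertices of $G_x$ are its \emph{inner} vertices. The \emph{width}, always denoted $w$, is the largest size of a boundary. For a graph of treewidth $t$, a decomposition of width $O(t)$ can be found in time $2^{O(t)}n$~\cite{BDDFLP,RS}; it has $O(tn)$ nodes. A decomposition is \emph{connected} if, for each node $x$ other than the root, both $E_x$ and $E\setminus E_x$ form connected subgraphs.

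\begin{lemma}[Barri\`ere et al.~\cite{BFFFNST}]\label{lem:connected}
Any branch decomposition of a $2$-edge-connected graph can be transformed in polynomial time into a connected branch decomposition of no greater width.
\end{lemma}

Call a vertex set $S$ \emph{inseparable} if no two of its vertices can be separated by deleting at most two other vertices of $G$.

\begin{lemma}\label{lem:decomposition}
In time $2^{O(t)}n^{O(1)}$ we can find a connected branch decomposition of $G$, of width $O(t)$, in which every boundary with more than two vertices is inseparable.
\end{lemma}
\begin{proof}
Split $G$ into its triconnected components~\cite{HT}. These are cycles, sets of parallel edges, and $3$-connected minors of $G$, linked by pairs of virtual edges. For the first two kinds take a connected decomposition of width two. For the third kind take a connected decomposition of width $O(t)$, using Lemma~\ref{lem:connected}. View these trees as unrooted. For each pair of virtual edges, delete the two corresponding leaves and join their neighbors. Finally, subdivide an edge to obtain a root.

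Each virtual edge of a component stands for a connected subgraph of $G$ that shares only its two endpoints with the rest of $G$. So the resulting decomposition is connected, and each of its boundaries is a boundary in the decomposition of one component. Any two vertices of a $3$-connected component are joined by three internally disjoint paths in that component, and hence in $G$.
\end{proof}

\subsection{Combinatorial enumeration of pages and maps}

\begin{lemma}\label{lem:count}
There are $2^{O(N+k)}$ graphs on the ordered vertex set $\{1,\dots,N\}$ with at most $k$ interleaved pairs of edges. Each has at most $2N+k$ edges.
\end{lemma}
\begin{proof}
Deleting at most $k$ edges leaves an outerplanar graph, which gives the bound on edges. Scan the vertices in order, keeping a list of open edges. At each vertex, first remove the edges that end there, latest first, and then append the edges that begin there, longest first. Record how many edges end and begin at each vertex and, for each removed edge, how many edges follow it in the list. These numbers determine the graph. The edges following a removed edge all interleave with it, so we have recorded $O(N+k)$ nonnegative integers with sum $O(N+k)$.
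\end{proof}

A \emph{rooted map} is a connected plane multigraph with a distinguished half-edge, considered up to orientation-preserving homeomorphism. There are $2^{O(m)}$ rooted maps with at most $m$ edges~\cite{Tutte}. They can be listed in time $2^{O(m)}$, by encoding a spanning tree and the remaining edges as two interleaved sequences of parentheses. The same bounds hold if vertices and edges carry labels from a set of constant size. There is at most one root-preserving isomorphism between two rooted maps.

\section{Drawings with few alternations}

Fix a branch decomposition of $G$, and number the edges of $G$ in the left-to-right order of the leaves. Then each set $E_x$ is an interval.

\subsection{Sorting flaps}
Let $P$ be the planarization of a drawing of $G$. Since $G$ is $2$-connected, $P-v$ is connected for every $v\in V$. For $u,v\in V$, a \emph{flap} of $\{u,v\}$ is either an edge $uv$ of $P$, or a component of $P-\{u,v\}$ together with its edges to $u$ and $v$. Every flap is attached to both $u$ and $v$. When there are several flaps, they are cyclically ordered around $u$, and in the reverse order around $v$. They can then be separated by arcs from $u$ to $v$ through faces of $P$, which cut the sphere into \emph{lunes} containing one flap each.

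A flap is \emph{plain} if it contains no crossing point, and its \emph{key} is then the least number of any of its edges. We call the drawing \emph{sorted} if, for every pair $\{u,v\}$ with at least three flaps, we can mark at most nine flaps so that the keys are monotone along every sequence of consecutive unmarked plain flaps.

\begin{lemma}\label{lem:sorted}
If $\crs_2(G)\le k$, then $G$ has a sorted drawing with at most $k$ crossings that has a spine.
\end{lemma}
\begin{proof}
Start with any drawing with at most $k$ crossings and a spine, and consider a pair $\{u,v\}$ with at least three flaps. By Lemma~\ref{lem:patch} we may assume that the spine crosses each side of each lune at most twice. Mark the lunes, at most four, that contain an end of the spine at $u$ or $v$.

In any other lune the spine consists of paths between points on the two sides. If one of these paths returns to the side where it started, it uses both points on that side, and no path joins the two sides. So there are two cases. Either the spine consists of one or two paths that all join the two sides, or the lune contains a curve from $u$ to $v$ whose interior avoids the spine. Call a lune of the second kind a \emph{barrier}, and choose one such curve in each barrier.

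The chosen curves cut the sphere into sectors. Removing $u$ and $v$ from the spine leaves two paths, so the spine visits at most two sectors. Every flap other than the edge $uv$ contains a vertex of $V\setminus\{u,v\}$. So for every barrier but one, the chosen curve borders a visited sector. There are therefore at most five barriers, and we mark them too.

In a maximal sequence of consecutive unmarked plain lunes, each lune is traversed by the same number of parallel paths of the spine. We may cut these lunes out and glue them back in the order of their keys. The spine remains a single closed curve, and $P$ is unchanged as an abstract graph.

This operation changes the cyclic order of edges only at $u$ and $v$. Any other pair contains a vertex different from both, so the cyclic order of its flaps is unchanged. Hence we can treat all pairs one after another.
\end{proof}

\subsection{Fences}
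Let $x$ be a node other than the root. Color an edge of $P$ \emph{inside} if it is part of an edge of $E_x$, and \emph{outside} otherwise. In each face of $P$ whose boundary has both colors, and for each maximal inside subwalk of that boundary, draw an arc through the face that joins the two corners at which the subwalk ends. These arcs form a plane multigraph $F_x$, the \emph{fence} of $x$.

The vertices of $F_x$ are the vertices of $S_x$ and the crossing points between $E_x$ and $E\setminus E_x$, so there are at most $w+k$ of them. Exactly one arc ends in each corner of $P$ whose two edges have different colors. Each face of $F_x$ contains edges of $P$ of exactly one color, and the two sides of an arc have different colors.

Any two sets $E_x$ are nested or disjoint, and so the same is true of the subwalks that they define in a face. We can therefore draw all fences at once so that different arcs have disjoint interiors, using a single arc when several nodes define the same subwalk.

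\begin{lemma}\label{lem:fence}
In a sorted drawing with at most $k$ crossings, every fence has $O(w+k)$ arcs. If the branch decomposition is connected, then every fence is connected.
\end{lemma}
\begin{proof}
Call a face of $F_x$ a \emph{digon} if it is bounded by two arcs joining the same two vertices of $G$. Let $d$ be the number of digons, $f$ the number of other faces, and $\ell$ the total boundary length of the other faces. Then $F_x$ has $d+\ell/2$ arcs, and Euler's formula gives $\ell/2\le w+k+f$.

There is no loop at a vertex $v\in V$, as it would disconnect $P-v$. So a face that is not a digon either has length at least three or touches a crossing point. At most $4k$ faces touch crossing points, so $f\le 4k+\ell/3$. It follows that $\ell=O(w+k)$.

To bound $d$, group the digons into \emph{bundles}, maximal sequences in which consecutive digons share an arc. Unless all faces are digons, each bundle borders another face, so there are at most $\ell+1$ bundles. Consider a bundle of $r\ge3$ digons between $u$ and $v$ that contains $j$ crossing points. Its contents form a sequence of consecutive flaps of $\{u,v\}$, each of a single color, and the color changes at least $r-1$ times along this sequence.

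At most $j+9$ of these flaps are marked or not plain, and each of them accounts for at most two changes. The rest form at most $j+10$ sequences with monotone keys. Since $E_x$ is an interval, each such sequence has at most two changes. Thus $r\le 4j+39$. Summing over the bundles gives $d=O(w+k)$.

Finally, if $F_x$ is disconnected, one of its faces contains a closed curve that separates two of its components. This curve avoids all edges of one color. Every vertex of $F_x$ is incident to edges of both colors, so the edges of that color do not form a connected subgraph.
\end{proof}

We call a drawing together with a spine \emph{tame} if the drawing is sorted, has at most $k$ crossings, and the spine crosses each arc of each fence at most twice. Cutting the spine at any point gives a linear order of $V$. A \emph{run} of a node $x$ is a maximal interval of inner vertices of $G_x$ in this order.

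\begin{lemma}\label{lem:tame}
If $\crs_2(G)\le k$, then $G$ has a tame drawing. There is an absolute constant $c$ such that, in a tame drawing, every node has at most $c(w+k)$ runs and boundary vertices in total.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sorted}, and then apply Lemma~\ref{lem:patch} to the arcs of all fences. The root has one run. For any other node $x$, the spine meets $F_x$ between every two consecutive runs, and by Lemma~\ref{lem:fence} it meets $F_x$ only $O(w+k)$ times.
\end{proof}

\section{$2$-page crossing minimization}

\subsection{Dynamic programming}
Suppose that for each node $x$ we are given a list $L_x$ of linear orders of $S_x$. A \emph{summary} for $x$ consists of
\begin{itemize}
\item a sequence of \emph{points}, in which each vertex of $S_x$ occurs once and all other points are anonymous, and
\item for each page and each pair of distinct points, a \emph{weight} in $\{0,1,2,\dots\}\cup\{\infty\}$.
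\end{itemize}
A book drawing of $G_x$ \emph{fits} the summary if its vertex order can be cut into intervals, one for each point in order, with two properties. The interval of a boundary vertex consists of that vertex alone, and the number of edges on a page between two intervals is at most the corresponding weight. An infinite weight will stand for edges that may not be crossed any further.

A summary is \emph{admissible} if it has at most $c(w+k)$ points, its order of $S_x$ belongs to $L_x$, its finite weights sum to at most $k$, and on each page the pairs of nonzero weight form a graph with at most $k$ interleaved pairs of edges. By Lemma~\ref{lem:count}, an admissible summary has $O(w+k)$ nonzero weights, and there are $|L_x|\,2^{O(w+k)}$ admissible summaries.

\begin{lemma}\label{lem:dp}
Given a branch decomposition and lists of size at most $\Lambda$, there is an algorithm that runs in time $\Lambda^2\,2^{O(w+k)}|E|$ and either finds a $2$-page drawing with at most $k$ crossings or fails. It succeeds whenever there is a tame drawing whose order of $S_x$ belongs to $L_x$ for every $x$.
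\end{lemma}
\begin{proof}
For each node we compute a table of admissible summaries, each with a cost of at most $k$. At a leaf we take the admissible summaries that have two points and a single nonzero weight, equal to $1$ or $\infty$, and give them cost zero. At a node $x$ with children $y$ and $z$, we choose an entry from each child's table and perform the following steps in all possible ways.
\begin{enumerate}
\item Merge the two sequences of points, preserving both orders and identifying only the common boundary vertices.
\item Add the two costs. For each pair of points from $y$ and pair of points from $z$ that now interleave, add the product of their weights on each page, with $0\cdot\infty=0$.
\item Add the two weight functions, and make all points outside $S_x$ anonymous.
\item Contract some intervals of anonymous points to single points. Add the weights of pairs that become equal, and discard pairs that lie within one interval.
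\item Raise some nonzero weights to $\infty$.
\end{enumerate}
We keep each admissible result with its least cost, provided that this cost is at most $k$. There are $2^{O(w+k)}$ choices for each pair of entries, which gives the time bound. The algorithm succeeds if the table at the root is nonempty.

Every entry is fitted by a drawing of $G_x$ whose number of crossings is at most its cost. To see this inductively, merge the intervals of the drawings of $G_y$ and $G_z$ as in Step~1. An edge of $G_y$ can cross an edge of $G_z$ only if their endpoints belong to four distinct interleaved points, so Step~2 accounts for all new crossings. At the root, tracing back the choices gives the required drawing.

Conversely, consider the book drawing given by a tame drawing that agrees with the lists. Define the \emph{true summary} of $x$ to have the boundary vertices and runs of $x$ as its points. For a given page and pair of points, all edges of $E_x$ that join these points on that page are crossed by the same edges of $E\setminus E_x$. Let the weight be $0$ if there are no such edges of $E_x$, their number if they are crossed by an edge of $E\setminus E_x$, and $\infty$ otherwise.

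The true summary is admissible. Lemma~\ref{lem:tame} bounds its length, each edge counted by a finite weight has its own crossing with an edge outside $E_x$, and interleaved pairs of nonzero weight give distinct crossings in $G_x$.

The true summary of $x$ arises from those of $y$ and $z$ by the five steps. In Step~2, two nonzero weights that are multiplied are both finite, so the new crossings are counted exactly. Each run of $x$ is a union of consecutive points of the merged sequence. A weight that is finite for $x$ is a sum of finite weights of $y$ and $z$, because an edge outside $E_x$ is outside both $E_y$ and $E_z$. By induction, each table contains the true summary, with a cost no greater than the number of crossings in $G_x$.
\end{proof}

\begin{theorem}\label{thm:linear}
For a graph $G$ with $n$ vertices and treewidth $t$, the number $k=\crs_2(G)$ and an optimal drawing can be computed in time $2^{O(k+t\log t)}n$.
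\end{theorem}
\begin{proof}
Use any branch decomposition of width $O(t)$, let $L_x$ contain all orders of $S_x$, and apply Lemmas \ref{lem:tame} and~\ref{lem:dp}.
\end{proof}

\subsection{Trees with few symmetries}
It remains to shorten the lists. For a tree $T$, let $\sym(T)$ be the product of $\deg_T(v)!$ over all vertices of degree at least three. A \emph{Steiner tree} for $S$ is a tree in $G$ that contains $S$ and has all of its leaves in $S$.

\begin{lemma}\label{lem:tree}
Let $S$ be an inseparable set with $3\le|S|\le w$. In time $2^{O(w)}|E|$ we can find a Steiner tree $T$ for $S$ such that, if $\crs(G)\le k$, then $\sym(T)=2^{O(w+k)}$.
\end{lemma}
\begin{proof}
Start with any Steiner tree $T$, and let $Z_d$ be its set of vertices of degree at least $d$. Suppose that, for some $d\ge6$, a path in $G-Z_{d-1}$ joins two components of $T-Z_d$. A shortest such path meets $T$ only at its endpoints. Adding it to $T$ creates a cycle through a vertex of $Z_d$. Delete a cycle edge at that vertex, and then prune leaves that are not in $S$.

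Consider the sum of $4^{\deg_T(v)}$ over the vertices of degree at least three. The deletion lowers this sum by at least $3\cdot4^{d-1}$, while the two endpoints of the path raise it by at most $2\cdot 4^{d-1}$. The sum is initially at most $w4^w$. So after $2^{O(w)}$ steps, each taking time $O(w|E|)$, no such path remains. We return the resulting tree.

Let $z_d=|Z_d|$, and fix $d\ge6$ with $z_d>0$. Contracting the components of $T-Z_d$ gives a tree with at least $(d-2)z_d$ leaves, so at least this many components contain a leaf of $T$. Choose one leaf from each of them. The chosen leaves belong to $S$ and, since no further step is possible, lie in different components of $G-Z_{d-1}$. As $S$ is inseparable, each of these components has at least three neighbors in $Z_{d-1}$.

Hence $G$ contains a subdivision of a simple bipartite graph with $Z_{d-1}$ on one side and $(d-2)z_d$ vertices of degree three on the other. This bipartite graph has a drawing with at most $k$ crossings, none between adjacent edges. Keep each vertex of the second side independently with probability $q=4/(d-2)$, and then delete one such vertex for each surviving crossing. What remains is planar and bipartite, so by Euler's formula it has at most $2z_{d-1}$ vertices on the second side. Taking expectations gives $4z_d-q^2k\le 2z_{d-1}$, that is,
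\[
z_d\le \frac{z_{d-1}}2+\frac{4k}{(d-2)^2}.
\]
This also holds when $z_d=0$. Let $A=\sum_{d\ge6}z_d\log d$. We have $z_5\le z_3\le w$, and $\log(d+1)\le1.1\log d$ for $d\ge 6$. Multiplying the inequality by $\log d$ and summing therefore gives $A\le 0.55A+O(w+k)$. Finally, $\log\sym(T)\le z_3\log 5!+A=O(w+k)$.
\end{proof}

\subsection{Listing the boundary orders}

\begin{lemma}\label{lem:lists}
Let $x$ be a node, other than the root, of a connected branch decomposition, and let $T$ be a Steiner tree for $S_x$. In time $2^{O(w+k)}\sym(T)+O(n)$ we can construct a list of at most $2^{O(w+k)}\sym(T)$ orders that contains the order of $S_x$ in every tame drawing.
\end{lemma}
\begin{proof}
Let $T^*$ be obtained from $T$ by suppressing the degree-two vertices outside $S_x$. It has at most $2w$ vertices. By choosing the image of one vertex and then permuting children, we can list all isomorphisms from any given tree to $T^*$ in time $2^{O(w)}\sym(T)$.

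Given a tame drawing, we define two maps. The first, $M_1$, is the union of $F_x$ and the drawing of $T$. Its vertices are those of $F_x$, those of $T^*$, and the points where $T$ crosses itself. The tree meets the fence only at vertices of the fence, so by Lemma~\ref{lem:fence} this map is connected and has $O(w+k)$ edges. Label each edge as belonging to the fence or the tree, and each vertex as a boundary vertex, another vertex of $T^*$, or a crossing point. The names of the vertices are not recorded. Even so, $M_1$ determines a tree isomorphic to $T^*$: at each crossing point on $T$, join its two tree edges, or join opposite pairs if there are four. One of the isomorphisms from this tree to $T^*$ restores the names of all boundary vertices.

The second map, $M_2$, is the union of $F_x$ and the spine. Its vertices are those of $F_x$ and the points where the spine crosses arcs, and its vertices and edges are again labeled only by their kind. It is connected, and by tameness it has $O(w+k)$ edges.

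Root both maps at the same end of the same arc of $F_x$. Because $F_x$ is connected, its two copies are identified by a unique isomorphism of rooted maps. We can thus transfer the names of the boundary vertices from $M_1$ to $M_2$, and read off their cyclic order along the spine.

To construct the list, try all pairs of labeled rooted maps with $O(w+k)$ edges and all tree isomorphisms. Whenever this decoding produces a cyclic order of $S_x$, output all linear orders obtained from it by rotation and reversal.
\end{proof}

\begin{theorem}\label{thm:main}
For a graph $G$ with $n$ vertices and treewidth $t$, the number $k=\crs_2(G)$ and an optimal drawing can be computed in time $2^{O(k+t)}n^{O(1)}$.
\end{theorem}
\begin{proof}
Take the decomposition from Lemma~\ref{lem:decomposition}. For a boundary with at most two vertices, list all orders. For any other boundary, compute the tree of Lemma~\ref{lem:tree}. If this tree violates the bound of that lemma, then $\crs_2(G)\ge\crs(G)>k$. Otherwise Lemma~\ref{lem:lists} gives a list of size $2^{O(k+t)}$. The result follows from Lemmas \ref{lem:tame} and~\ref{lem:dp}.
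\end{proof}

\section{Lower bound for bounded treewidth}

\subsection{Construction}
Consider a $3$-CNF formula with $M$ clauses and $N\le 3M$ variables, each of which occurs in some clause. Divide the clauses into $z$ groups of at most $\lceil M/z\rceil$ clauses each, and set $k=8Nz$. We build a graph $G$ with many parallel pieces, whose order will encode a truth assignment. For each group, a path that crosses all of the pieces will check this assignment.

A \emph{heavy edge} is an abbreviation for $2k+1$ internally disjoint paths of length three between the same two vertices. All other edges are \emph{ordinary}. By a \emph{wheel} we mean a $4$-cycle together with a hub adjacent to its four vertices. Drawn without crossings, a wheel has four triangular faces and one quadrilateral face.

Let $Y$ be the following graph of ordinary edges. Start with a wheel with cycle $p,a,q,b$ and hub $h$. For each of its four triangles add a vertex adjacent to the three corners. Add two more vertices, the \emph{ears}, adjacent to $p,a,q$ and to $p,b,q$ respectively. We call $p$ and $q$ the \emph{terminals} of $Y$. (Adding the edge $pq$ would give the non-Hamiltonian triangulation of Goldner and Harary~\cite{GH}.)

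The graph $G$ consists of two vertices $u$ and $v$ and the following parts.
\begin{description}
\item[Pieces.] There are $2N$ \emph{short} pieces, each with one copy of $Y$, and $2N$ \emph{long} pieces, each with three copies joined in series by identifying terminals. The only or middle copy of a piece is its \emph{main} copy. Every terminal has a heavy edge to $u$. Each terminal of a main copy also has an ordinary edge, called a \emph{strand}, to a new vertex that has a heavy edge to $v$.
\item[Frame.] There are vertices $s_1,\dots,s_{z+1}$ and heavy edges $us_1$ and $s_{z+1}v$. For each $j\le z$ there is a wheel $W_j$ of heavy edges, with cycle $s_j,\ell_j,s_{j+1},r_j$ and a new hub.
\item[Walls.] For each group $j$ there is a path from $\ell_j$ to $r_j$, called \emph{wall} $j$. It is a concatenation of \emph{entries}, one for each assignment to the variables of the group that satisfies its clauses. (If there is none, the formula is unsatisfiable.) Each vertex shared by two consecutive entries has a heavy edge to $s_j$.
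\item[Entries.] An entry consists of $4N+1$ ordinary edges alternating with $4N$ \emph{gates}. A \emph{narrow} gate is a single vertex, and a \emph{wide} gate is a heavy edge. Number the literals from $1$ to $2N$. Gates $i$ and $4N+1-i$ are narrow if the entry's assignment makes literal $i$ false, and wide otherwise.
\end{description}

To bound the treewidth we may treat heavy edges as single edges. After deleting $u$ and $v$, every block is an edge, a copy of $Y$, or a wheel $W_j$ with its wall and their connecting edges. The graph $Y$ has treewidth at most four, and a block of the last kind becomes a cycle when $s_j$ and the hub are deleted. So $G$ has treewidth at most six. Its size is $8^{M/z}(Mz)^{O(1)}$.

\subsection{Correctness}

\begin{lemma}\label{lem:sound}
If $\crs_2(G)\le k$, then the formula is satisfiable.
\end{lemma}
\begin{proof}
Take a drawing with at most $k$ crossings and a spine. Each heavy edge contains an uncrossed path, and we let one such path represent it. Let $\Pi$ be the path from $u$ to $v$ through the vertices $s_j$ and the hubs of the wheels $W_j$.

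We first locate the crossings. Wall $j$ joins $\ell_j$ to $r_j$, so it lies in the quadrilateral face of $W_j$. For each strand, that face also contains a path from $s_j$ to $s_{j+1}$, which follows $\Pi$ to $u$, passes through the strand to $v$, and returns along $\Pi$. These two paths must cross, so every strand crosses every wall. This accounts for $8Nz=k$ crossings. Hence every strand crosses every wall exactly once, and there are no other crossings.

The heavy edges from $s_j$ to wall $j$ divide the part of the quadrilateral face between $s_j$ and the wall into sectors, one for each entry. The vertex $u$ lies in one of these sectors, and so do all terminals. Thus all strands cross the same entry of wall $j$, which we call \emph{selected}.

The $8N$ paths from $u$ to $v$ through the strands do not cross each other or $\Pi$, so they are linearly ordered, starting from $\Pi$. The two paths of a piece are consecutive in this order, since the main copy connects them. A selected entry avoids $\Pi$, and therefore meets the paths in this order or its reverse. Consequently its subarcs between the two strands of each piece are disjoint, and occur in the order of the pieces or its reverse.

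Consider one such subarc $\gamma$. Together with parts of the two strands it forms an arc $\Gamma$ from $p$ to $q$, in the quadrilateral face of the wheel of the main copy. The wheel and $\Gamma$ have six faces. Each triangle contains its added vertex, and each of the other two faces contains an ear. If $\gamma$ contained no vertex, the spine could pass between these six faces only at the five vertices of the wheel, which is impossible. So $\gamma$ contains a gate. There are $4N$ pieces and $4N$ gates, so it contains exactly one.

We claim that this gate is wide if the piece is long. In any copy of $Y$, the spine enters and leaves each triangle, so at least eight of its ten ends at the wheel vertices lead into the four triangles. Moreover, every wheel vertex has such an end. Otherwise both ends at each of the other four would lead into the triangles, and the spine could never reach the fifth.

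Now let $\Phi$ be the one of the two faces bordering $\Gamma$ that does not contain $u$. The wheels of the two outer copies are connected to $u$ through their far terminals, so they lie in the other face bordering $\Gamma$. So do their triangles, since the main wheel and $\Gamma$ lie together with $u$ in the quadrilateral face of each outer wheel. Thus each of $p$ and $q$ has one end in a triangle of an outer copy and one end in a triangle of the main copy. All six ends at $a$, $b$ and $h$ must then lead into triangles of the main copy. No end at a wheel vertex leads into $\Phi$, so to visit the ear in $\Phi$ the spine must use two vertices of $\gamma$. This proves the claim.

Each entry reads the same in both directions. So the $2N$ positions of the long pieces are wide in all selected entries, and at least $N$ literals are made false by none of them. Every variable is assigned by some selected entry, so these literals include exactly one literal of each variable. The selected assignments therefore agree with each other, and together they satisfy the formula.
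\end{proof}

\begin{lemma}\label{lem:complete}
If the formula is satisfiable, then $\crs_2(G)\le k$.
\end{lemma}
\begin{proof}
Fix a satisfying assignment, and select the corresponding entry of each wall. Put $u$ and $v$ at the south and north poles, and lay out the frame and the pieces along meridians, with the long pieces in the $2N$ positions that correspond to true literals. The copies of $Y$ in each piece run from west to east, each with a northern and a southern ear, and the strands run north from them.

Wall $j$ follows a circle of latitude. Its selected entry goes around the sphere, crossing all strands, with one gate between the two strands of each piece. Its other entries and its edges to $s_j$ stay next to the frame. This drawing has $k$ crossings, none of them on heavy edges, and all gates at long pieces are wide.

Erase the interiors of the heavy edges, and let $O$ be the face that now surrounds both poles. We cover the remaining vertices by disjoint simple closed curves that avoid the interiors of the ordinary edges and that all meet $O$. In each copy of $Y$ there is an arc that visits $p,a,h,b,q$ in this order and passes, in between, through the vertices added to the triangles $pah$, $aqh$, $pbh$ and $bqh$.
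\begin{itemize}
\item For a long piece, concatenate its three arcs and close them up south of the piece. Add a second curve that descends from the north through one vertex of each gate of the piece, visits the northern ear of the main copy, and returns through the other vertex of each gate.
\item For a short piece, descend from the north through the vertices of its gates and its northern ear to $p$, follow the arc to $q$, and leave to the south. Group the $2N$ short pieces into consecutive pairs, and join the two paths of each pair in the north and in the south.
\item Every other vertex lies on the boundary of $O$, and receives a small loop in $O$.
\end{itemize}
While there is more than one curve, some path in $O$ joins two of them and otherwise avoids all of them, and we merge those two along the path. The final curve meets every face in which a heavy edge was drawn, so we can stretch it within those faces to cross every path of every heavy edge. Lemma~\ref{lem:subdivide}, with $j=0$, now gives a spine.
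\end{proof}

\begin{theorem}\label{thm:lower}
For graphs of treewidth at most six, deciding whether $\crs_2(G)\le k$ is $\NP$-complete. Unless ETH fails, it cannot be done in time $2^{o(k)}n^{O(1)}$.
\end{theorem}
\begin{proof}
The problem is in $\NP$, and for $z=M$ the construction is a polynomial-time reduction from $3$-SAT. For any constant $z$ we have $k=O(M)$. An algorithm with running time $2^{o(k)}n^C$ would then solve $3$-SAT in time $2^{3CM/z+o(M)}$. Since $z$ is arbitrary, this contradicts ETH by the sparsification lemma~\cite{IPZ}.
\end{proof}

\section{$1$-page and plane crossing minimization}

\begin{lemma}\label{lem:plane}
Let $G$ be a graph of treewidth $t$ in which some edges are declared uncrossable. We can find a drawing of $G$ with at most $k$ crossings, none on these edges, or determine that there is none, within either of the time bounds $2^{O(k+t\log t)}n$ and $2^{O(k+t)}n^{O(1)}$.
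\end{lemma}
\begin{proof}
Replace each uncrossable edge by $2k+1$ parallel paths of length two. In a drawing with at most $k$ crossings, one of these paths is uncrossed. So the required drawing exists if and only if the new graph has crossing number at most $k$. Now subdivide every edge $2k+2$ times. By Lemma~\ref{lem:subdivide}, applied with $F$ the set of all edges, the required drawing exists if and only if the resulting graph has $2$-page crossing number at most $k$. This graph has treewidth at most $\max(t,2)$ and $O((k+1)^2tn)$ vertices, and we apply the algorithm of Theorem \ref{thm:linear} or~\ref{thm:main} to it.
\end{proof}

\begin{lemma}[Bannister and Eppstein~\cite{BE}]\label{lem:tw}
The treewidth of a graph with $\crs_1(G)\le k$ is $O(\sqrt{k+1})$.
\end{lemma}

\begin{theorem}\label{thm:one}
For a graph $G$ with $n$ vertices, the number $k=\crs_1(G)$ and an optimal drawing can be computed in time $2^{O(k)}n$.
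\end{theorem}
\begin{proof}
To test a value of $k$, first check that the treewidth is $O(\sqrt{k+1})$, as Lemma~\ref{lem:tw} requires. Add a new vertex joined to all vertices of $G$ by uncrossable edges. A $1$-page drawing of $G$ extends to this graph without new crossings. Conversely, in any drawing in which the new star is uncrossed, a curve running around the star is a spine for $G$ with all edges on one side. The result follows from the first bound of Lemma~\ref{lem:plane}, since $t\log t=O(k+1)$.
\end{proof}

For the ordinary crossing number the treewidth is not bounded in advance, but it can be reduced. The following lemma is proved in Appendix~\ref{sec:reduction}.

\begin{lemma}\label{lem:reduction}
Let $e$ be an edge of $G$ such that $G-e$ is connected, and let a drawing of $G-e$ with at most $k$ crossings be given. In time $2^{O(k)}n^{O(1)}$ we can find a drawing of $G$ with at most $k$ crossings, or determine that there is none.
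\end{lemma}

\begin{theorem}\label{thm:plane}
For a graph $G$ with $n$ vertices, the number $k=\crs(G)$ and an optimal drawing can be computed in time $2^{O(k)}n^{O(1)}$.
\end{theorem}
\begin{proof}
Treat each connected component separately. To test a value of $k$, start from a plane drawing of a spanning tree, and add the other edges one at a time using Lemma~\ref{lem:reduction}.
\end{proof}

\section{Conclusion}
We have shown that $2$-page crossing minimization is single-exponential in the number of crossings and the treewidth, and that under ETH this is optimal in both parameters. We have not achieved this exponent and linear time simultaneously. The only steps of Theorem~\ref{thm:main} that are superlinear in $n$ are the construction of the connected decomposition and of the Steiner trees. Can they be carried out in time $2^{O(k+t)}n$? Grohe's conjecture in its linear-time form also remains open.

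Our lower bound relies on the constraints that the spine imposes on a $2$-page drawing, and it does not apply to $\crs_1$ or $\crs$. We do not know whether either of these numbers can be computed in time $2^{o(k)}n^{O(1)}$.

\appendix
\section{Proof of Lemma~\ref{lem:reduction}}\label{sec:reduction}

Let $e=ss'$, let $D_0$ be the given drawing, and let $P$ be its planarization, embedded in the plane with $s$ on the outer face. Let the \emph{layer} $V_i$, for $i\ge1$, consist of the vertices of $P$ that lie on the outer face once all earlier layers have been deleted. Any $h$ consecutive layers induce a graph of treewidth $O(h)$~\cite{Bod}.

An \emph{$i$-component} is a component $Q$ of the subgraph induced by the layers after $V_i$. Its outer boundary $B_Q=Q\cap V_{i+1}$ is connected, and all edges leaving $Q$ start in $B_Q$. The component lies in a bounded face of the subgraph induced by $V_i$. That face is bounded by a cycle $C_Q$, which contains all neighbors of $Q$.

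Call $i$ \emph{clean} if $V_{i-1}\cup V_i\cup V_{i+1}$ contains no crossing point, no endpoint of $e$, and no endpoint of an edge crossed in $D_0$. If $G$ has a drawing with at most $k$ crossings, fix one such drawing $D$. Call $i$ \emph{good} if it is clean and these three layers also contain no endpoint of an edge crossed in $D$. At most $3(9k+2)$ indices are not good, so some residue class modulo $h=27k+7$ consists of good indices. The algorithm tries every residue class that consists of clean indices.

\paragraph{Cutting the graph.}
Process the indices $i$ of the class from largest to smallest, and consider each $i$-component $Q$ that does not contain $s'$. It corresponds to a connected subgraph of $G$, because $G-e$ is connected and every path leaving $Q$ passes through $B_Q$. Split off a new graph consisting of $C_Q$, what currently remains of $Q$, and the edges between them. In the remaining graph, contract $Q$ to a single vertex, which we assign to layer $i+1$, and remove duplicate edges. Declare the edges at this vertex, and the edges of $C_Q$ in both graphs, to be uncrossable.

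Drawings of the two graphs can be combined without new crossings. In the first, $Q$ lies on one side of $C_Q$. In the second, the edges at the contracted vertex are uncrossed and occur in the cyclic order of $C_Q$. So the drawing of $Q$ and its attaching edges can be inserted into a thin neighborhood of these edges. Therefore, drawings of all the resulting graphs with at most $k$ crossings in total give a drawing of $G$ with at most $k$ crossings.

Conversely, for a class of good indices, $D$ yields such drawings. At each step we restrict the current drawing to the graph that is split off. For the remaining graph we delete all of $Q$ except a spanning tree of $B_Q$, and contract that tree. The tree and the edges declared uncrossable have no crossings in $D$, and no crossing is counted twice.

\paragraph{Bounding the treewidth.}
We show that, for a class of good indices, all the resulting graphs have treewidth $O(h)$. It is enough to consider their planarizations inherited from $D_0$, since restoring $e$ and the at most $2k$ crossed edges adds only $O(h)$ to the treewidth. For a graph that was split off, the planarization is a minor of $h+2$ consecutive layers.

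Let $H$ be the graph that remains at the end, and $H'$ the planarization of $H-e$. Let $i$ be an index of the class. If $s'$ lies in no $i$-component, then $H'$ has no vertices beyond layer $i+1$. Otherwise all such vertices come from the $i$-component $Q$ containing $s'$. In this case let $C'$ be the cycle in $V_{i-1}$ associated with the $(i-1)$-component containing $Q$.

Suppose that $H'$ has three disjoint paths from $C'$ to $B_Q$, and choose them minimal. Their interior vertices belong to $V_i$ or are contracted vertices of layer $i+1$. The cycle $C_Q$ separates $C'$ from $B_Q$ in the plane, so it runs across each of the three regions between these paths. Hence $C'$, $B_Q$ and the interiors of the three paths, together with subpaths of $C_Q$, form a model of $K_5$ as a minor, lacking only the edge between $C'$ and $B_Q$. All edges of this model are uncrossed in the drawing of $H$ obtained from $D$. The missing edge is supplied by a path of $H$ that runs outside $C'$ to $s$, along $e$, and within $Q$ from $s'$ to $B_Q$. This gives a planar drawing of $K_5$, a contradiction.

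By Menger's theorem, at most two vertices in layers $i-1$ to $i+1$ separate $C'$ from $B_Q$ in $H'$. They also separate all earlier layers from all later ones. After these separators are deleted for all $i$ in the class, each component of $H'$ spans $O(h)$ layers and is adjacent to a bounded number of consecutive separators. So $H'$ has treewidth $O(h)$.

\paragraph{The algorithm.}
We abandon a residue class if one of its graphs violates this treewidth bound. Otherwise we apply the second bound of Lemma~\ref{lem:plane} to each of its polynomially many graphs, with each budget from $0$ to $k$. If the optimal numbers of crossings sum to at most $k$, we combine the drawings. If no class succeeds, then $\crs(G)>k$. The total time is $2^{O(k)}n^{O(1)}$.\hfill\qed

\end{document}
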